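\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\pr}{Pr}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Top}{top}
\newcommand{\restr}{\upharpoonright}
\newcommand{\subs}{\subseteq}
\newcommand{\cat}{{}^\frown}
\newcommand{\tri}{\mathrel{\triangleright}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\numberwithin{equation}{section}

\begin{document}
\title{Productive chain conditions without weak compactness}
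\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Starting from a weakly compact cardinal, we obtain an inaccessible $\kappa$ such that $\kappa\nrightarrow[\kappa]^2_\kappa$, every $\kappa$-c.c.\ partial order has precaliber $\kappa$, and the $\kappa$-c.c.\ is preserved by products with fewer than $\kappa$ factors. This answers Todor\v{c}evi\'c's question of whether productivity of the $\kappa$-c.c.\ characterizes weak compactness. It also shows that the equivalence of square-brackets relations with Shelah's principle $\pr_1$, which holds at successors of singular cardinals, can fail at an inaccessible.
\end{abstract}
\maketitle

\section{Introduction}

Eisworth~\cite{eisworth} proved that at the successor of a singular cardinal, a coloring taking all values on every stationary rectangle can be converted into a witness for Shelah's principle $\pr_1$. Rinot~\cite{rectangles} then showed how to pass from squares to rectangles, and together their results give the following:
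\begin{quote}
If $\mu$ is singular and $\theta\leq\mu^+$, then
\begin{equation}\label{equivalence}
\mu^+\nrightarrow[\mu^+]^2_\theta\iff\pr_1(\mu^+,\mu^+,\theta,\cf(\mu)).
\end{equation}
\end{quote}
This paper concerns the extent to which such strong colorings must exist at other regular cardinals, and the problem about chain conditions which motivates them. We first recall the terminology.

\begin{definition}
Let $\kappa$ be a regular uncountable cardinal.
\begin{enumerate}
\item $\pr_1(\kappa,\kappa,\theta,\chi)$ says that some $c:[\kappa]^2\rightarrow\theta$ has the following property: given $\kappa$ pairwise disjoint members of $[\kappa]^{<\chi}$ and $k<\theta$, there are two of them, $a$ entirely below $b$, such that $c$ is constantly $k$ on $a\times b$.
\item The $\kappa$-c.c.\ is {\em productive} if the product of any two $\kappa$-c.c.\ partial orders is $\kappa$-c.c.
\item A partial order has {\em precaliber $\kappa$} if for every sequence $\langle p_\alpha:\alpha<\kappa\rangle$ of conditions there is an $X\in[\kappa]^\kappa$ such that each finite subset of $\{p_\alpha:\alpha\in X\}$ has a lower bound.
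\end{enumerate}
\end{definition}

An argument of Galvin~\cite{galvin} shows that $\pr_1(\kappa,\kappa,2,\omega)$ refutes the productivity of the $\kappa$-c.c. Shelah~\cite{cardarith,572} established this principle for every successor $\kappa>\aleph_1$. On the other hand, the $\kappa$-c.c.\ is productive if $\kappa$ is weakly compact. Todor\v{c}evi\'c asked whether the converse holds for regular $\kappa>\aleph_1$; see \cite[Question 8.4.27]{walks}, and see~\cite{products} for the history of the problem, which goes back to the 1980s. Rinot~\cite{products} obtained a partial converse: if $\kappa>\aleph_1$ is regular and the $\kappa$-c.c.\ is productive, then $\kappa$ is weakly compact in $L$. We show that the full converse cannot be proved.

\begin{mainthm}
Assume {\sf GCH}, and let $\kappa$ be weakly compact. There is a generic extension in which {\sf GCH} holds, $\kappa$ is inaccessible, and
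\begin{enumerate}
\item $\kappa\nrightarrow[\kappa]^2_\kappa$, so $\kappa$ is not weakly compact,
\item every $\kappa$-c.c.\ partial order has precaliber $\kappa$, and
\item every full-support product of fewer than $\kappa$ many $\kappa$-c.c.\ partial orders is $\kappa$-c.c.
\end{enumerate}
\end{mainthm}

By Rinot's theorem, the consistency strength of the hypothesis is optimal. In our model the square-brackets relation fails with the largest possible number of colors, yet $\pr_1(\kappa,\kappa,2,\omega)$ is false, so~(\ref{equivalence}) has no {\sf ZFC} analogue for inaccessible cardinals. Parts (1) and (2) reproduce the behavior of $\aleph_1$ under Martin's Axiom: for $\kappa=\aleph_1$, part (1) is a theorem of Todor\v{c}evi\'c~\cite{acta}, and part (2) is equivalent to ${\sf MA}_{\aleph_1}$ by~\cite{tv}.

The closest earlier result we know is due to Cox and L\"ucke~\cite{cl}. They showed that $\kappa$-Knaster orders can be closed under products of fewer than $\kappa$ factors at an inaccessible which is not weakly compact. They use Kunen's method~\cite{kunen} of adding a $\kappa$-Suslin tree whose generic branch restores weak compactness, and that tree is itself a counterexample to the productivity of the $\kappa$-c.c.

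We also start from Kunen's idea, and we borrow from~\cite{cfm} and~\cite{hlh} the technique of controlling an iteration by a further forcing which makes it closed. Our dichotomy concerning pairs of extensions of a condition resembles one used by Shelah in~\cite{276}. The main new device is that each stage adds, along with an antichain or a centered set, a tree whose nodes carry conditions from the forcing that would restore weak compactness. Branches through these trees take the iteration past limit stages, and the freedom to split the trees preserves~(1). The iteration itself does not need $\kappa$ to be inaccessible, and the last section contains an application to successors of singular cardinals.

\section{Background material}

\noindent{\sf Forcing}

\smallskip

We write $q\leq p$ when $q$ is stronger than $p$. Powers of a partial order have full support and are ordered coordinatewise. An order is {\em $\kappa$-closed} if decreasing sequences of length less than $\kappa$ have lower bounds, and {\em $\kappa$-distributive} if any fewer than $\kappa$ dense open sets have dense intersection. We use two standard facts about the forcing $\Add(\kappa,1)$ which adds a Cohen subset of $\kappa$. The second is obtained by Silver's iteration adding a Cohen subset to each inaccessible up to and including $\kappa$; see~\cite{cummings} and~\cite{kunen}.

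\begin{proposition}\label{standard}
\begin{enumerate}
\item If $\kappa^{<\kappa}=\kappa$, then every atomless $\kappa$-closed order of cardinality $\kappa$ is forcing equivalent to $\Add(\kappa,1)$.
\item If {\sf GCH} holds and $\kappa$ is weakly compact, then there is a generic extension satisfying {\sf GCH} in which $\kappa$ is weakly compact and remains so after forcing with $\Add(\kappa,1)$.
\end{enumerate}
\end{proposition}

\noindent{\sf Filters}

\smallskip

All our filters are proper. A filter on $\kappa$ {\em decides} $A$ if it contains $A$ or $\kappa\setminus A$.

\begin{lemma}\label{filter}
Let $\kappa$ be weakly compact, let $U$ be a $\kappa$-complete filter on $\kappa$ with at most $\kappa$ generators, and let $A_i\subs\kappa$ for $i<\kappa$. Then $U$ extends to a $\kappa$-complete filter with at most $\kappa$ generators which decides every $A_i$.
\end{lemma}
\begin{proof}
Let $\langle E_i:i<\kappa\rangle$ generate $U$, and put $A^0_i=A_i$ and $A^1_i=\kappa\setminus A_i$. The sequences $s\in{}^{<\kappa}2$ with $\bigcap_{i\in\dom(s)}(E_i\cap A_i^{s(i)})\neq\emptyset$ form a $\kappa$-tree. The intersections along a cofinal branch generate the required filter.
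\end{proof}

\noindent{\sf Boolean algebras}

\smallskip

Let $B$ be a Boolean algebra and $B^+=B\setminus\{0\}$. A subset of $B^+$ is {\em open} if it is closed downward in $B^+$. An example is
\[
b^\perp=\{c\in B^+:b\wedge c=0\}.
\]
If $\kappa^{<\kappa}=\kappa$ and $B$ is a $\kappa$-c.c.\ algebra of size at most $\kappa$, then so is its completion. In a complete $\kappa$-c.c.\ algebra, every $\kappa$-complete filter has a least element.

\medskip

\noindent{\sf Trees}

\smallskip

A {\em stump} is a nonempty $S\subs{}^{\leq\gamma}2$, for some $\gamma<\kappa$, such that $|S|<\kappa$, $S$ is closed under initial segments, and every member of $S$ has an extension in $\Top(S):=S\cap{}^\gamma2$. A stump $S'$ {\em end-extends} $S$ if $S'\cap{}^{\leq\gamma}2=S$. For incomparable sequences $s$ and $t$, we let $\Delta(s,t)$ be the first place at which they differ.

\section{The closure lemma}\label{iteration}

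In this section and the next, we assume only that $\kappa$ is uncountable and $\kappa^{<\kappa}=\kappa$. The following definition lists what a single stage of the iteration requires.

\begin{definition}
Let $\HH$ be a partial order and $0<n<\omega$. Let $\Sigma$ be a set of pairs $(a,\vec r)$, where $a\in[\kappa]^{<\omega}$ and $\vec r$ is a finite sequence of elements of $\HH^n$. A {\em family} is a function $f$ from a nonempty set of size less than $\kappa$ into $\HH^n$. For $x\in[\kappa]^{<\kappa}$, we call $(x,f)$ {\em acceptable} if $(a,f\circ e)\in\Sigma$ for every finite $a\subs x$ and every finite one-to-one sequence $e$ from $\dom(f)$.

We say $\Sigma$ is a {\em scheme over $\HH$} if the following hold.
\begin{itemize}
\item[(S1)] Membership in $\Sigma$ is preserved by strengthening the entries of $\vec r$.
\item[(S2)] $(\emptyset,f)$ is acceptable for some family $f$ with a single entry.
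\item[(S3)] If $(x,f)$ is acceptable, then $(x\cup\{\alpha\},f')$ is acceptable for some $\alpha\notin x$ and $f'\leq f$.
\item[(S4)] If $(x,f)$ is acceptable and $t\in\dom(f)$, then there is an $f'\leq f$ with the following property. Given $l<n$ and $u_0,u_1\leq f'(t)(l)$, there are $r_0,r_1\leq f'(t)$ with $r_0(l)\leq u_0$ and $r_1(l)\leq u_1$ such that $(x,g)$ is acceptable, where $g$ results from $f'$ by replacing the entry $f'(t)$ with the two entries $r_0$ and $r_1$.
\end{itemize}
The {\em trivial scheme} has $n=1$ and contains all pairs.
\end{definition}

Given a scheme $\Sigma$, let $\QQ(\Sigma)$ consist of a weakest condition together with all triples $(x,S,\ell)$ such that
\begin{itemize}
\item $S$ is a stump,
\item $\ell:S\rightarrow\HH^n$, and $\ell(t)\leq\ell(s)$ whenever $s\subs t$, and
\item $(x,\ell\restr\Top(S))$ is acceptable.
\end{itemize}
We put $(x',S',\ell')\leq(x,S,\ell)$ if $x\subs x'$, $S'$ end-extends $S$, and $\ell\subs\ell'$. We refer to $\ell(t)$ as the {\em label} of $t$.

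Now fix an iteration $\langle\PP_\eta,\dot\QQ_\xi:\eta\leq\kappa^+,\ \xi<\kappa^+\rangle$, with supports of size less than $\kappa$, of the following form. Write $G_\eta$ for the generic filter on $\PP_\eta$. In $V[G_\xi]$ we have $\QQ_\xi=\QQ(\Sigma_\xi)$ for some scheme $\Sigma_\xi$ over the order $\HH_\xi$ defined below, and $\Sigma_0$ is trivial. The unions of the three components of the generic triples at stage $\xi$ are denoted $X_\xi$, $S_\xi$, and $\ell_\xi$. In $V[G_\eta]$, the order $\HH_\eta$ consists of all functions $h$ such that
\[
\dom(h)\in[\eta\times\kappa]^{<\kappa}\quad\text{and}\quad h(\xi,i)\in S_\xi\text{ for all }(\xi,i)\in\dom(h).
\]
We put $h'\leq h$ if $\dom(h)\subs\dom(h')$ and $h(\xi,i)\subs h'(\xi,i)$ for all $(\xi,i)\in\dom(h)$. Thus $\HH_\eta$ adds $\kappa$ branches through each tree built so far.

A label is made up of nodes of earlier trees, which have labels of their own, and we need notation for following such references. An {\em address from $\xi$ to $\zeta$} is a finite sequence $\sigma=\langle(l_1,\zeta_1,i_1),\dots,(l_m,\zeta_m,i_m)\rangle$ with $\xi>\zeta_1>\dots>\zeta_m=\zeta$, $l_j<\omega$, and $i_j<\kappa$. The empty sequence is an address from $\xi$ to $\xi$. For $t\in S_\xi$ we define $t^\sigma\in S_\zeta$ by
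\[
t^\emptyset=t\quad\text{and}\quad t^{(l,\zeta',i)\cat\tau}=\bigl(\ell_\xi(t)(l)(\zeta',i)\bigr)^\tau,
\]
whenever the right side makes sense. Since labels get stronger as we go up a tree,
\begin{equation}\label{monotone}
\text{if $t^\sigma$ is defined and $t\subs w\in S_\xi$, then $w^\sigma$ is defined and $t^\sigma\subs w^\sigma$.}
\end{equation}

\begin{definition}
A condition $p\in\PP_\eta$ is {\em flat} if for each $\xi\in\supp(p)$,
\begin{itemize}
\item $p(\xi)$ is the canonical name of a triple $(x^p_\xi,S^p_\xi,\ell^p_\xi)\in V$, and
\item whenever $t\in\Top(S^p_\xi)$ and $w=\ell^p_\xi(t)(l)(\zeta,i)$ is defined, we have $\zeta\in\supp(p)$ and $w\in\Top(S^p_\zeta)$.
\end{itemize}
Let $\DD_\eta\subs\PP_\eta*\dot\HH_\eta$ consist of the pairs $(p,h)\in V$ such that $p$ is flat, $h$ is a function with domain in $[\supp(p)\times\kappa]^{<\kappa}$, and $h(\xi,\cdot)$ has range exactly $\Top(S^p_\xi)$ for each $\xi\in\supp(p)$.
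\end{definition}

If $(p,h)\in\DD_\eta$, then any $h(\xi,i)^\sigma$ which is defined can be computed from $(p,h)$, and it is a top node of the relevant stump of $p$. Also, since every node of a stump lies below a top node,
\begin{equation}\label{project}
\text{if $(p,h)\in\DD_\eta$ and $p'\leq p$ is flat, then some $(p',h')\in\DD_\eta$ extends $(p,h)$.}
\end{equation}

\begin{lemma}\label{closure}
Let $\delta<\kappa$ be a limit ordinal, and let $\langle(p_\nu,h_\nu):\nu<\delta\rangle$ be decreasing in $\DD_\eta$. There is a lower bound $(p,h)\in\DD_\eta$ such that $\supp(p)=\bigcup_\nu\supp(p_\nu)$ and every top node of each $S^p_\zeta$ has the form
\begin{equation}\label{thread}
\bigcup_{\nu_0\leq\nu<\delta}h_\nu(\xi,i)^\sigma,
\end{equation}
where $\sigma$ is an address from $\xi$ to $\zeta$ and $h_{\nu_0}(\xi,i)^\sigma$ is defined.
\end{lemma}
\begin{proof}
For $\zeta\in\bigcup_\nu\supp(p_\nu)$, let $L_\zeta$ be the set of all sequences of the form~(\ref{thread}) whose address ends at $\zeta$. There are fewer than $\kappa$ of these, and they all have the same length, namely the supremum of the top levels of the stumps $S^{p_\nu}_\zeta$. Put
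\[
x^p_\zeta=\bigcup_\nu x^{p_\nu}_\zeta\quad\text{and}\quad S^p_\zeta=L_\zeta\cup\bigcup_\nu S^{p_\nu}_\zeta.
\]
Each top node of $S^{p_\nu}_\zeta$ is a value of $h_\nu(\zeta,\cdot)$, and so has an extension in $L_\zeta$. Hence $S^p_\zeta$ is a stump with top level $L_\zeta$, and it end-extends each $S^{p_\nu}_\zeta$.

Keep all the old labels. If $b\in L_\zeta$ is given by~(\ref{thread}), label it with the coordinatewise union of the labels of the nodes $h_\nu(\xi,i)^\sigma$. These nodes are initial segments of $b$, so the label depends only on $b$, and it agrees with the old label if the stumps at $\zeta$ are eventually constant. An entry of this label at $(l,\zeta',i')$ is given by~(\ref{thread}) with the address $\sigma\cat(l,\zeta',i')$, so it lies in $L_{\zeta'}$.

We check by induction on $\zeta$ that $p\restr\zeta$ is a condition below every $p_\nu\restr\zeta$. The only point at issue is that $p\restr\zeta$ forces $(x^p_\zeta,\ell^p_\zeta\restr L_\zeta)$ to be acceptable. Take a finite $a\subs x^p_\zeta$ and finitely many distinct members of $L_\zeta$. For large $\nu$, we have $a\subs x^{p_\nu}_\zeta$, and the chosen nodes restrict to distinct top nodes of $S_\zeta^{p_\nu}$. Now use the fact that $p_\nu$ is a condition, together with~(S1).

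Thus $p$ is flat. To obtain $h$, take the coordinatewise union of the $h_\nu$, and list the remaining top nodes at unused coordinates.
\end{proof}

\begin{lemma}\label{flat}
For each $\eta\leq\kappa^+$, the flat conditions are dense in $\PP_\eta$, the order $\PP_\eta$ is $\kappa$-distributive, and $\DD_\eta$ is dense in $\PP_\eta*\dot\HH_\eta$.
\end{lemma}
\begin{proof}
We first show that the first assertion implies the others. By~(\ref{project}), dense open subsets of $\PP_\eta$ pull back to dense open subsets of $\DD_\eta$, so Lemma~\ref{closure} gives distributivity. Meeting fewer than $\kappa$ dense open sets, we then obtain:
\begin{itemize}
\item[$(*)$] If $p\in\PP_\eta$ forces fewer than $\kappa$ given statements of the form $t\in\dot S_\xi$ or $\alpha\in\dot X_\xi$, then there is a flat $p'\leq p$ with $t\in S^{p'}_\xi$, respectively $\alpha\in x^{p'}_\xi$, in each instance.
\end{itemize}
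Given $(p,\dot h)$, we can therefore decide $\dot h$, apply $(*)$ to its values, extend these values to top nodes, and list the other top nodes at unused coordinates. The result lies in $\DD_\eta$.

We prove the first assertion by induction on $\eta$. Let $p\in\PP_{\xi+1}$. Extend $p\restr\xi$ to decide $p(\xi)$, which we may assume is a triple $(x,S,\ell)$. By $(*)$ there is a flat extension $q\in\PP_\xi$ whose stumps contain every node occurring in a label. For each $t\in\Top(S)$, add the node $t\cat0$, and label it by extending each entry of $\ell(t)$ to a top node of the corresponding stump of $q$. By (S1) this yields a flat extension of $p$.

If $\cf(\eta)\geq\kappa$, then supports are bounded in $\eta$ and there is nothing to prove. If $\eta$ is a limit of smaller cofinality, let $\langle\eta_\nu:\nu<\cf(\eta)\rangle$ be increasing and cofinal in $\eta$. Using the induction hypothesis, (\ref{project}), and Lemma~\ref{closure}, build a decreasing sequence of $(p_\nu,h_\nu)\in\DD_{\eta_\nu}$ with $p_\nu\leq p\restr\eta_\nu$. A lower bound provides a flat extension of $p$.
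\end{proof}

\begin{corollary}\label{basic}
The order $\PP_{\kappa^+}$ is $\kappa$-distributive and $\kappa^+$-c.c., and it has a dense subset of size $\kappa^+$. Moreover, for $0<\eta<\kappa^+$,
\begin{enumerate}
\item $\PP_\eta*\dot\HH_\eta$ is forcing equivalent to $\Add(\kappa,1)$,
\item in $V[G_\eta]$, we have $|\HH_\eta|=\kappa$, and $\HH_\eta^\theta$ is $\kappa$-distributive for $0<\theta<\kappa$, and
\item $|X_\eta|=\kappa$.
\end{enumerate}
\end{corollary}
\begin{proof}
A flat condition has only $\kappa$ possible values at each coordinate, so the chain condition follows from the $\Delta$-system lemma. The order $\DD_\eta$ is $\kappa$-closed and of size $\kappa$, and it is atomless because a stump at coordinate $0$ has incompatible end-extensions. This gives~(1). The closure of $\DD_\eta$ also shows that $\HH_\eta$ is forced to be $\kappa$-distributive, and a bijection between $\kappa\times\theta$ and $\kappa$ induces an isomorphism of $\HH_\eta^\theta$ with $\HH_\eta$. Finally, if (3) failed, then distributivity and $(*)$ would give a flat $p$ forcing $\dot X_\eta=x^p_\eta$, contrary to~(S3).
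\end{proof}

\section{The coloring lemma}

We now show that $S_0$ carries a strong coloring, regardless of which schemes are used. Fix $\pi:\kappa\rightarrow\kappa$ in $V$ taking each value unboundedly often, and define $c:[S_0]^2\rightarrow\kappa$ by
\[
c(s,t)=\begin{cases}\pi(\Delta(s,t))&\text{if $s$ and $t$ are incomparable,}\\ 0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{coloring}
In $V[G_{\kappa^+}]$, the tree $S_0$ has size $\kappa$, and $c$ maps $[Z]^2$ onto $\kappa$ for every $Z\subs S_0$ of size $\kappa$. In particular, $S_0$ is a $\kappa$-Aronszajn tree and $\kappa\nrightarrow[\kappa]^2_\kappa$.
\end{lemma}
\begin{proof}
Fix a color $k<\kappa$. The purpose of (S4) is the following claim.

\begin{claim}\label{split}
Let $t\in S_\xi$, and let $\sigma$ be an address from $\xi$ to $0$ with $t^\sigma$ defined. Then $t$ has extensions $t_0,t_1\in S_\xi$ such that $t_0^\sigma$ and $t_1^\sigma$ are incomparable and $c(t_0^\sigma,t_1^\sigma)=k$.
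\end{claim}
\begin{proof}
We use induction on $\xi$, and argue by density in $\QQ_\xi$ over $V[G_\xi]$. Let $(x,S,\ell)$ be a condition with $t\in S$. By~(\ref{monotone}) we may assume $t\in\Top(S)$. If $\xi=0$, extend all top nodes to a level $\gamma$ with $\pi(\gamma)=k$, and then split each of them.

If $\xi>0$, write $\sigma=(l,\zeta,i)\cat\tau$. Apply (S4) to $x$, $\ell\restr\Top(S)$, and $t$ to obtain $f'$, and put $w=f'(t)(l)(\zeta,i)$. Then $w^\tau$ is defined, so the induction hypothesis gives extensions $w_0,w_1\in S_\zeta$ of $w$ which are as required for $\tau$. For $m<2$, let $u_m$ be $f'(t)(l)$ with its value at $(\zeta,i)$ changed to $w_m$, and take $r_0$ and $r_1$ from (S4). Add a level to $S$ consisting of the two nodes $t_m=t\cat m$, labeled $r_m$, and the nodes $s\cat0$, labeled $f'(s)$, for $s\in\Top(S)\setminus\{t\}$. This is a condition, and it forces $w_m^\tau\subs t_m^\sigma$.
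\end{proof}

Since $k$ was arbitrary, it follows that $|S_0|=\kappa$. Suppose now that $(p_0,h_0)\in\DD_{\kappa^+}$, $0\in\supp(p_0)$, and $p_0$ forces that $\dot Z\subs\dot S_0$ has size $\kappa$ and contains no pair of color $k$. Let $\dot Y$ name the downward closure of $\dot Z$.

The two nodes $t_0^\sigma$ and $t_1^\sigma$ of Claim~\ref{split} cannot both lie in $Y$. Hence, if $(p,h)\leq(p_0,h_0)$, $\sigma$ ends at $0$, and $h(\xi,i)^\sigma$ is defined, then there is an extension $(p',h')\in\DD_{\kappa^+}$ with $p'\Vdash h'(\xi,i)^\sigma\notin\dot Y$. By~(\ref{monotone}), this property persists under further extension. Each $(p,h)$ presents fewer than $\kappa$ such triples $(\xi,i,\sigma)$, and $\DD_{\kappa^+}$ is $\kappa$-closed. So we can build a decreasing sequence $\langle(p_m,h_m):m<\omega\rangle$ such that
\[
p_{m+1}\Vdash h_{m+1}(\xi,i)^\sigma\notin\dot Y
\]
whenever $\sigma$ ends at $0$ and $h_m(\xi,i)^\sigma$ is defined.

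Let $(p,h)$ be the lower bound provided by Lemma~\ref{closure}. Every top node of $S^p_0$ has the form~(\ref{thread}), so $p$ forces that none of them lies in $\dot Y$. Thus $p$ forces $\dot Z\subs S^p_0$, which is impossible as $|S^p_0|<\kappa$.
\end{proof}

\section{The antichain lemma}

In this section $\HH$ is any partial order, and $B$ is a Boolean algebra of size at most $\kappa$, whose underlying set we identify with a subset of $\kappa$.

\begin{definition}
A {\em system on $B$} is a triple $(n,s,F)$, where $0<n<\omega$, $s\in\HH^n$, and $F=\langle F_r:r\leq s\rangle$ is such that
\begin{itemize}
\item $F_r$ is a $\kappa$-complete filter on the set $B^+$ which is generated by open sets, and
\item $F_r\subs F_{r'}$ whenever $r'\leq r$.
\end{itemize}
For $r\leq s$ we define the open set
\[
K(r)=\{b\in B^+:b^\perp\in F_{r'}\text{ for some }r'\leq r\},
\]
and for $r_0,r_1\leq s$ we write
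\[
r_0\tri r_1\iff K(r)\in F_{r_0}\text{ for every }r\leq r_1.
\]
The system {\em splits} if every $r\leq s$ has extensions $r_0$ and $r_1$ with $r_0\tri r_1$.
\end{definition}

One should think of $r$ as a partial description of a future member of an antichain. Then $r_0\tri r_1$ says that an element chosen now according to $r_0$ can be made disjoint from one chosen later according to $r_1$. The relation is preserved when either side is strengthened. It need not be symmetric, and we say $r_0$ and $r_1$ are {\em separated} if $r_0\tri r_1$ and $r_1\tri r_0$. Note that
\begin{equation}\label{disjoint}
\text{if $F_{r_0}$ and $F_{r_1}$ have disjoint members, then $r_0$ and $r_1$ are separated.}
\end{equation}
Indeed, if $Y_0\in F_{r_0}$ and $Y_1\in F_{r_1}$ are open and disjoint, then $Y_1\subs b^\perp$ for each $b\in Y_0$, and so $Y_0\subs K(r)$ for all $r\leq r_1$.

\begin{lemma}\label{antichain}
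If some system on $B$ splits, then there is a scheme over $\HH$ such that $x$ is an antichain in $B^+$ whenever $(x,f)$ is acceptable.
\end{lemma}
\begin{proof}
The first task is to improve the system so that it splits symmetrically while leaving any one coordinate free.

\begin{claim}\label{free}
There is a system $(n,s,F)$ on $B$ such that whenever $r\leq s$, $l<n$, and $u_0,u_1\leq r(l)$, there are separated $r_0,r_1\leq r$ with $r_0(l)\leq u_0$ and $r_1(l)\leq u_1$.
\end{claim}
\begin{proof}
Consider any system $(n,s,F)$. If every pair $r_0,r_1\leq s$ can be extended to a pair whose filters have disjoint members, then by~(\ref{disjoint}) this system satisfies the claim. Otherwise, there are $s_0,s_1\leq s$ such that $F_{r_0}\cup F_{r_1}$ generates a filter $F^*_{r_0\cat r_1}$ for all $r_0\leq s_0$ and $r_1\leq s_1$. Then $(2n,s_0\cat s_1,F^*)$ is a system, which we call a {\em double} of the original. The set $K(r_0\cat r_1)$ computed in the double includes $K(r_0)\cup K(r_1)$, and therefore
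\begin{equation}\label{double}
r_0\tri r_0'\ \text{ or }\ r_1\tri r_1'\quad\Longrightarrow\quad r_0\cat r_1\tri r_0'\cat r_1'.
\end{equation}

Start with a system which splits, and double it twice. If either doubling is impossible, we are done. Otherwise, each condition $r$ of the resulting system consists of four blocks, each a condition of the original system. Given $l$, $u_0$, and $u_1$, choose two blocks not containing the coordinate $l$. Define $r_0,r_1\leq r$ so that the restriction of $r_0$ to the first of these blocks is $\tri$-related to that of $r_1$, the reverse holds on the second, and $r_m(l)=u_m$ for $m<2$. By~(\ref{double}), $r_0$ and $r_1$ are separated.
\end{proof}

Fix a system as in the claim. Put $(a,\vec r)\in\Sigma$ if
\begin{itemize}
\item $a$ is an antichain in $B^+$,
\item the entries of $\vec r$ extend $s$ and are pairwise separated, and
\item $b^\perp\in F_r$ for each $b\in a$ and each entry $r$ of $\vec r$.
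\end{itemize}
Conditions (S1) and (S2) are clear, and Claim~\ref{free} gives (S4) with $f'=f$.

For (S3), let $(x,f)$ be acceptable. Pick $t\in\dom(f)$ and separated $r_0,r_1\leq f(t)$, and let $g$ be $f$ with $f(t)$ replaced by $r_1$. Then $r_0\tri g(w)$ for every $w\in\dom(f)$, so
\[
\bigcap_{b\in x}b^\perp\cap\bigcap_{w\in\dom(f)}K(g(w))\in F_{r_0}.
\]
Choose $d$ in this set, noting that $d\notin x$, and choose $f'(w)\leq g(w)$ with $d^\perp\in F_{f'(w)}$ for each $w$. Then $(x\cup\{d\},f')$ is acceptable.
\end{proof}

\section{The centered set lemma}

We next examine the case where Lemma~\ref{antichain} does not apply. This is where weak compactness is used.

\begin{lemma}\label{centered}
Let $\kappa$ be inaccessible. Let $\HH$ be an order of size $\kappa$ which forces $\kappa$ to be weakly compact, and all of whose powers of length less than $\kappa$ are $\kappa$-distributive. Let $0<\theta<\kappa$, and for each $j<\theta$ assume:
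\begin{itemize}
\item $B_j$ is a complete $\kappa$-c.c.\ Boolean algebra of size at most $\kappa$,
\item no system on $B_j$ splits, and
\item $\langle p^j_\alpha:\alpha<\kappa\rangle$ is a sequence in $B_j^+$.
\end{itemize}
Then:
\begin{enumerate}
\item there are $\alpha<\beta<\kappa$ such that $p^j_\alpha\wedge p^j_\beta\neq0$ for all $j<\theta$, and
\item there is a scheme over $\HH$ such that $\bigwedge_{\alpha\in a}p^0_\alpha\neq0$ whenever $(x,f)$ is acceptable and $a\subs x$ is finite.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{filter}, there is an $\HH$-name $\dot U^0$ for a $\kappa$-complete filter on $\kappa$, with at most $\kappa$ generators, which contains the co-bounded sets and decides $\{\alpha:p^j_\alpha\leq b\}$ for all $j<\theta$ and $b\in B_j$. For $h\in\HH$, the elements $b\in B_j$ such that
\[
h\Vdash\{\alpha:p^j_\alpha\leq b\}\in\dot U^0
\]
form a $\kappa$-complete filter in $B_j$. Let $v_j(h)\in B_j^+$ be its least element. For a finite sequence $r$ from $\HH$, put $v_j(r)=\bigwedge_l v_j(r(l))$. These values decrease as conditions get stronger. Say that $r$ {\em respects} $b\in B_j$ if $b\wedge v_j(r')\neq0$ for all $r'\leq r$. This property passes to extensions, rearrangements, and subsequences of $r$. Define
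\[
A_j(b,r)=\{\alpha<\kappa:r\text{ respects }b\wedge p^j_\alpha\}.
\]

There are at most $\kappa$ sets of this form, so Lemma~\ref{filter} gives a name $\dot U^1$ for a $\kappa$-complete filter extending $\dot U^0$ and deciding all of them. For $h\in\HH$, let $U_h$ be the $\kappa$-complete filter $\{A\subs\kappa:h\Vdash A\in\dot U^1\}$. We have
\begin{equation}\label{join}
A\in U_h\Longrightarrow v_j(h)\leq\bigvee_{\alpha\in A}p^j_\alpha.
\end{equation}
To see this, let $b$ be the join on the right. The set $\{\alpha:p^j_\alpha\leq b\}$ includes $A$, so $h$ forces it into $\dot U^1$, and it is already decided by $\dot U^0$.

Fix $j$ for the moment, and drop it from the notation. Suppose $r\in\HH^n$ respects $b$, where $n>0$. Let $F^b_r$ be generated by the open sets
\[
Y(A_0,\dots,A_{n-1})=\{d\in B^+:d\leq b\text{ and }(\forall l<n)(\exists\alpha\in A_l)[d\leq p_\alpha]\},
\]
where $A_l\in U_{r(l)}$. These sets are nonempty by~(\ref{join}), so $F^b_r$ is a $\kappa$-complete filter, and $(n,r,F^b)$ is a system on $B$. Taking $A_l=\{\alpha:p_\alpha\leq v(r(l))\}$, we see that
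\begin{equation}\label{cone}
\{d\in B^+:d\leq b\wedge v(r)\}\in F^b_r.
\end{equation}
Call $r$ {\em stable for $b$} if it respects $b$ and has no extensions $r_0$ and $r_1$ with $r_0\tri r_1$ in this system. Stability passes to extensions. Since no system on $B$ splits, every $r$ which respects $b$ has an extension which is stable for $b$.

\begin{claim}\label{stable}
Let $r\in\HH^n$ be stable for $b$.
\begin{itemize}
\item[(a)] The sequence $r\cat r$ respects $b$.
\item[(b)] If $l<n$, $h\leq r(l)$, and $r_1\leq r$, then there are $h'\leq h$ and $r'\leq r_1$ with $A(b,r')\in U_{h'}$.
\end{itemize}
\end{claim}
\begin{proof}
If $r_0,r_1\leq r$ and $b\wedge v(r_0)\wedge v(r_1)=0$, then $r_0\tri r_1$ by~(\ref{cone}) and~(\ref{disjoint}). This proves~(a).

Suppose (b) fails, and let $r_0$ be $r$ with $r(l)$ replaced by $h$. Given $r'\leq r_1$, the set $E=\kappa\setminus A(b,r')$ lies in $U_h$, because $\dot U^1$ decides it. For each $\alpha\in E$ there is an $r''\leq r'$ with $b\wedge p_\alpha\wedge v(r'')=0$, and then $p_\alpha^\perp\in F^b_{r''}$ by~(\ref{cone}). So the open set $K(r')$ contains $p_\alpha$ for all $\alpha\in E$, and hence it belongs to $F^b_{r_0}$. Thus $r_0\tri r_1$, contradicting stability.
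\end{proof}

We can now prove (1). Every $h\in\HH$ respects $1$, so by distributivity there is an $h$ which is stable for $1$ in each $B_j$. By Claim~\ref{stable}(b) and the distributivity of $\HH^2$, there are $h_0,h_1\leq h$ with $A_j(1,h_1)\in U_{h_0}$ for all $j<\theta$. Choose $\alpha\in\bigcap_jA_j(1,h_1)$. Since $h_1$ respects $p^j_\alpha$, no extension of $h_1$ forces $\{\beta:p^j_\beta\leq-p^j_\alpha\}$ into $\dot U^0$. Therefore
\[
\{\beta:p^j_\alpha\wedge p^j_\beta\neq0\}\in U_{h_1}
\]
for each $j<\theta$, and any $\beta>\alpha$ in the intersection of these sets is as required.

For (2), we take $j=0$ and write $p_a=\bigwedge_{\alpha\in a}p_\alpha$. Our scheme has $n=1$, and
\[
(a,\vec r)\in\Sigma\iff\vec r\text{ respects }p_a.
\]
Conditions (S1) and (S2) are clear. Let $(x,f)$ be acceptable, and fix $t\in\dom(f)$. Call $(a,e)$ {\em relevant} if $a\subs x$ is finite and $e$ is a finite one-to-one sequence from $\dom(f)$ in which $t$ occurs. There are fewer than $\kappa$ relevant pairs, so the distributivity of $\HH^{\dom(f)}$ gives an $f'\leq f$ such that $f'\circ e$ is stable for $p_a$ whenever $(a,e)$ is relevant.

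Extend $f'$ to a family $f^+$ by adding a new index $t^*$ with $f^+(t^*)=f'(t)$. Up to rearrangement, any finite subfamily of $f^+$ is a subsequence of $(f'\circ e)\cat(f'\circ e)$ for some $e$ as above. By Claim~\ref{stable}(a), the pair $(x,f^+)$ is acceptable. Together with (S1), this proves~(S4).

By Claim~\ref{stable}(b), for each relevant $(a,e)$ the open set
\[
\{g\leq f^+:A(p_a,g\circ e)\in U_{g(t^*)}\}
\]
is dense below $f^+$. Choose $g$ in all of these sets. As $U_{g(t^*)}$ is $\kappa$-complete and contains the co-bounded sets, there is an $\alpha\notin x$ belonging to $A(p_a,g\circ e)$ for every relevant $(a,e)$. Then $(x\cup\{\alpha\},g\restr\dom(f))$ is acceptable, which proves~(S3).
\end{proof}

\section{Main Theorem}

It remains to choose the schemes.

\begin{theorem}[Main Theorem]\label{main}
Assume {\sf GCH}, and let $\kappa$ be weakly compact. There is a generic extension in which {\sf GCH} holds, $\kappa$ is inaccessible, and
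\begin{enumerate}
\item $\kappa\nrightarrow[\kappa]^2_\kappa$, so $\kappa$ is not weakly compact,
\item every $\kappa$-c.c.\ partial order has precaliber $\kappa$, and
\item every full-support product of fewer than $\kappa$ many $\kappa$-c.c.\ partial orders is $\kappa$-c.c.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition~\ref{standard}, we may assume that $\kappa$ remains weakly compact after forcing with $\Add(\kappa,1)$. We define an iteration as in Section~\ref{iteration}. By Corollary~\ref{basic}, for $0<\eta<\kappa^+$ the order $\HH_\eta$ satisfies the hypotheses of Lemma~\ref{centered} in $V[G_\eta]$.

A {\em task} consists of an ordinal $0<\theta<\kappa$ and, for each $j<\theta$, a Boolean algebra $B_j$ on a subset of $\kappa$ together with a sequence $\langle p^j_\alpha:\alpha<\kappa\rangle$ in $B_j^+$. A task is coded by a subset of $\kappa$. Since $2^\kappa=\kappa^+$ and the iteration is $\kappa^+$-c.c., the usual bookkeeping assigns a task in $V[G_\eta]$ to each stage $\eta>0$, in such a way that every task in the final model is assigned to some stage. Working in $V[G_\eta]$ with $\HH=\HH_\eta$, we choose $\Sigma_\eta$ as follows.

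\smallskip
\noindent{\em Case 1.} If some $B_j$ is not $\kappa$-c.c., let $\Sigma_\eta$ be trivial.

\noindent{\em Case 2.} If Case 1 fails and the completion of some $B_j$ carries a system which splits, take $\Sigma_\eta$ from Lemma~\ref{antichain}. By Corollary~\ref{basic}(3), this stage adds an antichain of size $\kappa$ to that completion, and hence to its dense subalgebra $B_j$.

\noindent{\em Case 3.} Otherwise, Lemma~\ref{centered} applies to the completions of the $B_j$, and we take $\Sigma_\eta$ from its second part.
\smallskip

By Corollary~\ref{basic}, the model $V[G_{\kappa^+}]$ has the same cardinals as $V$, it satisfies {\sf GCH}, and $\kappa$ is inaccessible there. Lemma~\ref{coloring} gives~(1).

For (2) and (3), work in this model. Let $0<\theta<\kappa$, and for $j<\theta$ let $\langle p^j_\alpha:\alpha<\kappa\rangle$ be a sequence in a $\kappa$-c.c.\ order $P_j$. Let $B_j$ be the subalgebra of the regular open algebra of $P_j$ generated by the images of the $p^j_\alpha$. A finite set of these images has nonzero meet exactly when the corresponding conditions have a lower bound in $P_j$. Up to isomorphism we have defined a task, which was assigned to some stage $\eta$. Each $B_j$ is $\kappa$-c.c.\ in the final model, so Case 3 occurred at that stage.

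It follows that every finite subset of $\{p^0_\alpha:\alpha\in X_\eta\}$ has a lower bound. Since $|X_\eta|=\kappa$, this proves~(2). By Lemma~\ref{centered}(1), there are $\alpha<\beta$ such that $p^j_\alpha$ and $p^j_\beta$ are compatible for all $j<\theta$, and this proves~(3).
\end{proof}

\section{Consequences}

We begin with the exact strength of a negative answer to Todor\v{c}evi\'c's question.

\begin{theorem}
The following are equiconsistent over {\sf ZFC}:
\begin{enumerate}
\item There is a weakly compact cardinal.
\item There is a regular $\kappa>\aleph_1$, not weakly compact, such that the $\kappa$-c.c.\ is productive.
\end{enumerate}
\end{theorem}
\begin{proof}
Given (1), apply Theorem~\ref{main} over $L$. Given (2), the cardinal $\kappa$ is weakly compact in $L$ by~\cite{products}.
\end{proof}

Next we verify the failure of~(\ref{equivalence}) mentioned in the introduction.

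\begin{corollary}
In the model of Theorem~\ref{main}, we have $\kappa\nrightarrow[\kappa]^2_\kappa$, but $\pr_1(\kappa,\kappa,2,\omega)$ fails. Moreover, there is a $\kappa$-Aronszajn tree but no $\kappa$-Suslin tree.
\end{corollary}
\begin{proof}
We recall Galvin's argument. Suppose $d$ witnesses $\pr_1(\kappa,\kappa,2,\omega)$, and for $m<2$ let $P_m$ consist of the finite sets on whose pairs $d$ is constantly $m$, ordered by reverse inclusion. The $\Delta$-system lemma shows that each $P_m$ is $\kappa$-c.c., whereas the pairs $(\{\alpha\},\{\alpha\})$ form an antichain in $P_0\times P_1$. For the last statement, use Lemma~\ref{coloring} and the fact that a $\kappa$-Suslin tree does not have precaliber $\kappa$.
\end{proof}

Finally, we return to successors of singular cardinals. Here the iteration can destroy all Suslin trees while retaining both an Aronszajn tree and the equation $2^\mu=\mu^+$.

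\begin{theorem}
Let $\mu$ be the limit of an increasing $\omega$-sequence of supercompact cardinals. There is a generic extension in which $\mu$ is a strong limit cardinal, $2^\mu=\mu^+$, and there is a $\mu^+$-Aronszajn tree but no $\mu^+$-Suslin tree.
\end{theorem}
\begin{proof}
Let $\kappa=\mu^+$. By Laver's preparation~\cite{laver}, we may assume that each of the given cardinals remains supercompact after any $\kappa$-directed closed forcing. After one such forcing we may also assume $2^\mu=\kappa$ and $2^\kappa=\kappa^+$. Magidor and Shelah~\cite{ms} proved that there are no Aronszajn trees at the successor of a singular limit of strongly compact cardinals. So by Corollary~\ref{basic}(1), in any iteration as in Section~\ref{iteration} and for $0<\eta<\kappa^+$, the order $\HH_\eta$ adds a cofinal branch to every $\kappa$-tree of $V[G_\eta]$.

Suppose $R$ is a $\kappa$-Suslin tree in $V[G_\eta]$, and let $\dot b$ be an $\HH_\eta$-name for a cofinal branch. Let $B$ be the regular open algebra of $R$ under the reverse order, and write $[y]$ for the image of $y\in R$. For $h\in\HH_\eta$, let $F_h$ be generated by the single open set
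\[
\{d\in B^+:d\leq[y]\text{ whenever }h\Vdash y\in\dot b\}.
\]
This set is nonempty: the nodes which $h$ forces into $\dot b$ form a chain of size less than $\kappa$, and $h$ forces that $\dot b$ continues above them. Since $h$ cannot decide $\dot b$, it has two extensions forcing incomparable nodes into $\dot b$. By~(\ref{disjoint}) the system splits, so Lemma~\ref{antichain} provides a scheme which adds an antichain of size $\kappa$ to $R$.

Use bookkeeping to consider each $\kappa$-tree of the final model at some stage, taking the trivial scheme if it is not Suslin there. Then no $\kappa$-Suslin tree remains, while $S_0$ is Aronszajn by Lemma~\ref{coloring}. The iteration adds no subsets of $\mu$, so $2^\mu=\mu^+$ still holds.
\end{proof}

The proof of Theorem~\ref{main} restores weak compactness without adding bounded subsets of $\kappa$, so it applies only to strongly inaccessible cardinals. We do not know whether the $\kappa$-c.c.\ can be productive for a regular $\kappa$ with $\aleph_1<\kappa<2^{\aleph_0}$.

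\end{document}
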